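\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Closed Hamiltonian stationary Lagrangian surfaces]{The topological types of closed Hamiltonian stationary Lagrangian surfaces in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed surfaces occur as Hamiltonian stationary Lagrangian surfaces in $\C^2$. A closed surface has such an immersion if and only if it has a Lagrangian immersion and is not the sphere. In particular, every positive genus occurs. Moreover, a closed surface has a Hamiltonian stationary Lagrangian embedding if and only if it has a Lagrangian embedding. The surfaces are obtained by reflection from eigenfunctions of mixed boundary value problems on polygons.
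\end{abstract}
\maketitle

\section{Introduction}

An immersion $f\colon M\to\C^2$ of a surface is Lagrangian if it pulls back the standard symplectic form to zero. The holomorphic volume form then restricts to $e^{i\beta}$ times the area form, where $\beta$ is the locally defined \emph{Lagrangian angle}. Following Oh \cite{oh}, we call $f$ \emph{Hamiltonian stationary} if its area is critical under Hamiltonian variations, which means that $\beta$ is harmonic. This condition is local, so $M$ need not be orientable. It is also the equation for the regular part of the Lagrangian area minimizers of Schoen and Wolfson \cite{sw}.

Closed solutions of Euler characteristic zero are well understood. Products of circles are embedded examples. Castro and Urbano \cite{cu} found further tori, and there are immersed Klein bottles \cite{cu}, \cite{mironov}. H\'elein and Romon \cite{hr1}, \cite{hr2} showed that $f$ solves a linear Dirac equation once $\beta$ is given, and obtained all tori as Fourier polynomials. Leschke and Romon \cite{lr} regard the solutions as holomorphic sections of a quaternionic line bundle, and compute the spectral curves and Darboux transforms of these tori.

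For a surface of genus $g\ge2$ the same linear equation has real index $4(1-g)$. It is thus overdetermined, and neither Fourier series nor spectral curves are available. There are many non--compact solutions \cite{anciaux}, discs with conical singularities \cite{gor}, and a compactness theory for closed surfaces of any genus \cite{chen_ma}. To our knowledge, however, no closed example of negative Euler characteristic has been found in $\C^2$, and no closed embedded example other than a torus.

Some restrictions come from the Lagrangian condition alone. A closed connected surface has a Lagrangian immersion into $\C^2$ exactly when its Euler characteristic $\chi$ is even, by the Gromov--Lees theorem \cite{lees}. It has a Lagrangian embedding exactly when it is the torus, or is non--orientable with $\chi=-4n$ for some $n\ge1$. Here the embeddings are due to Givental \cite{givental}, the congruence to Audin \cite{audin}, and the exclusion of the Klein bottle to Shevchishin \cite{shev}, see also \cite{nem}. In addition, a Hamiltonian stationary sphere would have constant $\beta$ and so be minimal, which is impossible.

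We prove that there are no other restrictions (Theorem \ref{thm:main}): \emph{every closed surface other than the sphere which has a Lagrangian immersion into $\C^2$ has a Hamiltonian stationary one, and every closed surface which has a Lagrangian embedding into $\C^2$ has a Hamiltonian stationary one.}

We first reduce the Dirac equation to a scalar Helmholtz equation, and determine the boundary conditions under which a solution on a polygon extends by reflection. For orientable surfaces we use the first eigenfunction of a mixed Dirichlet--Neumann problem on a rectangle. Its positivity excludes branch points, and there is a single real period, which changes sign. Generating a closed surface by reflections goes back to Lawson \cite{lawson}, and period arguments of this kind are familiar from Karcher's work \cite{karcher}.

For the embedded surfaces we start from an explicit Klein bottle which meets itself along a circle, and replace this circle by $2n$ small necks. This is analogous to Kapouleas' desingularization of minimal surfaces \cite{kap}. Topologically each neck is a Lagrangian surgery \cite{polt}. Geometrically it is a Lawlor neck \cite{lawlor} whose ends turn slowly; Hamiltonian stationary necks with rotational symmetry appear in \cite{ac}. Since the equation is linear, existence again comes down to an eigenvalue and a period. Embeddedness is more delicate, because the two sheets of the Klein bottle are not transverse. We compute their first order displacement between the necks, and show that it has a sign for every $n\ge1$.

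\section{Holomorphic sections and reflections}

We recall the linear description of Lagrangian surfaces \cite{hr1}, \cite{hr2} in complex notation, compare also \cite{gor}. Let $\zeta=\xi+i\eta$ be a conformal coordinate, with $*d\xi=d\eta$ and $*d\eta=-d\xi$. For a real function $\theta$ and a map $f=(z,w)$ into $\C^2$ consider the equation
\begin{equation}\label{eq:dirac}
dw=ie^{2i\theta}*d\bar z,\quad\text{that is}\quad
w_\xi=-ie^{2i\theta}\bar z_\eta,\quad w_\eta=ie^{2i\theta}\bar z_\xi\,.
\end{equation}
Its solutions are the holomorphic sections of \cite{lr}. The equation says that $f_\eta=ie^{2i\theta}(-\bar w_\xi,\bar z_\xi)$. Thus $f_\xi$ and $f_\eta$ are Hermitian orthogonal, both have length $|dz|$, and their determinant is $ie^{2i\theta}|dz|^2$. Wherever $dz\ne0$, the map $f$ is therefore a conformal Lagrangian immersion with $\beta=2\theta+\frac\pi2$.

\begin{lemma}\label{lem:helmholtz}
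Let $\theta$ be harmonic on a simply connected Riemann surface, and let $u$ be a complex solution of
\begin{equation}\label{eq:helmholtz}
\Delta u+|\nabla\theta|^2u=0\,.
\end{equation}
For $z=e^{i\theta}u$, equation \eqref{eq:dirac} has a solution $w$, unique up to a constant. The map $f=(z,w)$ is a Hamiltonian stationary immersion wherever $du+iu\,d\theta\neq0$, and
\begin{equation}\label{eq:flux}
\Div(\nabla w-2iw\nabla\theta)=0\,.
\end{equation}
\end{lemma}

\begin{proof}
The right hand side of \eqref{eq:dirac} is closed since
\[
\Div(e^{-2i\theta}\nabla z)=e^{-i\theta}(\Delta u+|\nabla\theta|^2u)=0\,.
\]
Moreover $dz=e^{i\theta}(du+iu\,d\theta)$. Finally, $dz=-ie^{2i\theta}*d\bar w$ is closed, so $\Delta w=2i\nabla\theta\cdot\nabla w$. This is \eqref{eq:flux}.
\end{proof}

By a \emph{polygon} $\Omega$ we mean a compact, simply connected Riemann surface with boundary and $N$ corners, each of which has a conformal chart into a quadrant.

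\begin{definition}
Let $\theta$ be harmonic and let $u$ solve \eqref{eq:helmholtz} on $\Omega$, both with finite Dirichlet integral. We call $(\theta,u)$ \emph{admissible} if on each side one of the following conditions holds in the weak sense, and adjacent sides have different types:
\begin{itemize}
\item[(Z)] $\partial_\nu\theta=0$ and $u=0$;
\item[(W)] $\partial_\nu\theta=0$ and $\partial_\nu u=0$;
\item[(L)] $\theta=\theta_0$ and $\Im(e^{-i\varphi}u)=\partial_\nu\Re(e^{-i\varphi}u)=0$, with constants $\theta_0,\varphi$.
\end{itemize}
To a side $e$ of type Z, W or L we assign, respectively, the isometry
\[
\sigma_e(z,w)=(-z,w),\qquad (z,-w),\qquad
\big(e^{2i(\theta_0+\varphi)}\bar z,\,e^{2i(\theta_0-\varphi)}\bar w\big)\,.
\]
\end{definition}

Let $\tau$ be the conformal reflection in $e$. An admissible pair extends across $e$ as a weak solution, with $(\theta,u)\circ\tau$ equal to
\[
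(\theta,-u),\qquad(\theta,u),\qquad(2\theta_0-\theta,\,e^{2i\varphi}\bar u)
\]
in the three cases. Reflecting twice extends it around a corner. By elliptic regularity $\theta$, $u$ and $f$ are real analytic up to the boundary, including the corners.

From \eqref{eq:dirac} we obtain $\tau^*df=\sigma_e\,df$. In particular, $w$ is constant on a side of type W, and $\Im(e^{-i(\theta_0-\varphi)}w)$ is constant on a side of type L. We call these constants the \emph{periods} of $f$. Sides of type Z have no period. If all periods vanish, then $f\circ\tau=\sigma_ef$ for every side.

\begin{prop}\label{prop:closing}
Let $(\theta,u)$ be admissible, with $dz\ne0$ on $\Omega$ and with vanishing periods. Suppose that the $\sigma_e$ generate a finite group $\Gamma$. Let $M$ be the quotient of $\Gamma\times\Omega$ by $(g,P)\sim(g\sigma_e,P)$ for $P\in e$. Then $M$ is a closed connected surface with
\[
\chi(M)=|\Gamma|\Big(1-\frac N4\Big),
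\]
and $F[g,P]=gf(P)$ is a Hamiltonian stationary Lagrangian immersion. The surface $M$ is orientable if and only if some homomorphism $\Gamma\to\{\pm1\}$ maps every $\sigma_e$ to $-1$.
\end{prop}

\begin{proof}
The isometries of two adjacent sides are distinct commuting involutions, so four copies of $\Omega$ meet at each corner. Hence $M$ is a closed surface with $|\Gamma|$ faces, $N|\Gamma|/2$ edges and $N|\Gamma|/4$ vertices. In the charts given by reflection, $F$ is the analytic extension of $f$ followed by a unitary or antiunitary map, and such maps preserve Hamiltonian stationary Lagrangian immersions. An orientation of $M$ is a choice of signs for the faces which alternates across every edge.
\end{proof}

\section{Surfaces of higher genus}

We apply Proposition \ref{prop:closing} with a real function $u$. Fix $n\ge1$ and put $A=\pi+\frac{\pi}{2n}$. For $a\in[\frac\pi2,\pi]$ and $B>0$ let
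\[
\Omega=[0,A]\times[0,B],\qquad\theta=\xi\,.
\]
We regard the point $\zeta=a$ as a fifth corner, with chart $\sqrt{\zeta-a}$. Let $u\ge 0$ be the normalized first eigenfunction of $-\Delta$ with Dirichlet conditions on the upper side and on $[0,a]\times\{0\}$, and with Neumann conditions elsewhere.

The first eigenvalue is simple, depends continuously on $(a,B)$, and lies between $\pi^2/4B^2$ and $\pi^2/B^2$. Rescaling $\eta$ in the Rayleigh quotient shows that it decreases strictly with $B$. Hence it equals $1$ for a unique $B=B(a)$, which is continuous in $a$. With this choice $(\theta,u)$ is admissible. The Dirichlet sides have type Z, the side $[a,A]\times\{0\}$ has type W, and the vertical sides have type L with $\varphi=0$.

\begin{lemma}\label{lem:pentagon}
We have $dz\ne0$ on $\Omega$. For some $a\in(\frac\pi2,\pi]$ and a suitable constant of integration, all periods vanish.
\end{lemma}

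\begin{proof}
Off the closed Dirichlet sides we have $u>0$ and $d\theta\neq0$, so the imaginary part of $du+iu\,d\theta$ is not zero. On the Dirichlet sides $du\neq0$ by Hopf's lemma. This includes their endpoints, which become smooth boundary points after reflection in the adjacent Neumann side.

Normalize $w$ to vanish on the side of type W. Then $w(A)=0$, so the right side has zero period. On $[0,a]\times\{0\}$ we have $w_\xi=-ie^{i\xi}u_\eta$. The period of the left side is therefore
\[
\mathcal P(a)=\Im w(0)=\int_0^a u_\eta(\xi,0)\cos\xi\,d\xi\,.
\]
It is continuous in $a$, since it can also be computed along a path from $A$ to $0$ which stays away from $a$. As $u_\eta(\xi,0)>0$ for $\xi<a$, we have $\mathcal P(\frac\pi2)>0$.

Now let $a=\pi$. Extend $u$ evenly to the cylinder $(\R/2A\Z)\times[0,B]$, and let $\tau$ be the reflection $\xi\mapsto\pi-\xi$. Define $\tilde u=\max(u,u\circ\tau)$ on the half $\frac\pi2\le\xi\le\frac\pi2+A$, and $\tilde u=\min(u,u\circ\tau)$ on the other half. On the first half $\tau$ does not increase the distance to $\xi=0$, so $\tilde u$ still vanishes on $[-\pi,\pi]\times\{0\}$. It also has the same $L^2$ norm and Dirichlet integral as $u$. Being positive, $u$ spans the first eigenspace on the cylinder, and we conclude that $\tilde u=u$. Thus $u_\eta(\pi-\xi,0)\ge u_\eta(\xi,0)$ for $0<\xi<\frac\pi2$, and
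\[
\mathcal P(\pi)=\int_0^{\pi/2}\big(u_\eta(\xi,0)-u_\eta(\pi-\xi,0)\big)\cos\xi\,d\xi\le0\,.
\]
The intermediate value theorem completes the proof.
\end{proof}

\begin{theorem}\label{thm:genus}
For every $n\ge1$ the closed orientable surface of genus $n+1$ has a Hamiltonian stationary Lagrangian immersion into $\C^2$ which does not factor through a non--trivial covering.
\end{theorem}

\begin{proof}
Choose $a$ as in Lemma \ref{lem:pentagon}. Since $e^{2iA}=e^{i\pi/n}$, the group $\Gamma$ consists of the $8n$ maps
\[
e^{i\pi j/n}(z,\pm w)\quad\text{and}\quad e^{i\pi j/n}(\bar z,\pm\bar w),\qquad j\in\Z/2n\Z\,.
\]
Sending the former to $\pm1$ and the latter to $\mp1$ is a homomorphism which maps every $\sigma_e$ to $-1$. With $N=5$, Proposition \ref{prop:closing} gives an orientable surface with $\chi=-2n$.

Suppose that $F$ factors through a covering. The zero set of $d\beta$ is then a union of fibers. It consists of the $2n$ copies of the corner $a$. At the $n$ copies given by unitary elements of $\Gamma$, the tangent planes $e^{i(a+\pi j/n)}(\R\times i\R)$ are distinct, and $\beta$ has a strict local maximum along the curve $z=0$. At the other $n$ copies the tangent planes are again distinct, and $\beta$ has a strict local minimum along this curve. So no two zeros lie in the same fiber, and the covering has degree one.
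\end{proof}

\section{Necks}

To construct non--orientable surfaces we perturb the explicit solutions
\begin{equation}\label{eq:model}
\theta=\xi,\quad u_0=e^{i\gamma\xi}\cos k\eta,\quad
f_0=(z_0,w_0)=\big(e^{i(1+\gamma)\xi}\cos k\eta,\ b\,e^{i(1-\gamma)\xi}\sin k\eta\big),
\end{equation}
where $|\gamma|<1$, $k=\sqrt{1-\gamma^2}$ and $b=k/(1-\gamma)$. For rational $\gamma$ these are equivariant tori and Klein bottles as in \cite{mironov}. We put $B_0=\frac{\pi}{2k}$.

For $(a,B)$ near $(0,B_0)$ and small $t>0$, let $\Omega$ be the rectangle $R=[-A,A]\times[-B,B]$ with the half disc of radius $t$ around $p=a+iB$ removed. We consider three cases:
\begin{itemize}
\item[(a)] $\gamma=-\frac35$ and $A=\frac{5\pi}8$;
\item[(b)] $\gamma=-\frac13$ and $A=\frac{3\pi}{8n}$ with $n$ odd, and $\kappa(\zeta)=\bar\zeta$;
\item[(c)] $\gamma=-\frac13$ and $A=\frac{3\pi}{8n}$ with $n$ even, and $\kappa(\zeta)=-\zeta$.
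\end{itemize}
In cases (b) and (c) we also remove the half disc of radius $t$ around $\kappa(p)$. We call the semicircles \emph{waists}, and denote by $r$ the distance to the nearest of their centers.

The horizontal sides have type Z. The sides $\xi=\pm A$ have type L with $\theta_0=\pm A$ and $\varphi=\pm\gamma A$, as they do for \eqref{eq:model}. The waists have type L with $\theta_0=\varphi=-\frac\pi8$, except that $\theta_0=\varphi=\frac\pi8$ on the lower waist in case (c).

These conditions determine the harmonic function $\theta$. To describe it, let $G$ be the harmonic function on $R$ which vanishes on the vertical sides, has Neumann conditions on the horizontal sides, and equals $\log r+g_0+O(r)$ near $p$. In cases (b) and (c) it has a second pole, with $G\circ\kappa=G$ and $G\circ\kappa=-G$ respectively. Define $\eps$ by
\[
\eps(\log t+g_0)=-\tfrac\pi8-a\,,
\]
so that $\eps$ is comparable to $1/|\log t|$. The function $\theta-\xi-\eps G$ is $O(t)$ on the waists and has homogeneous boundary conditions elsewhere. The maximum principle and rescaled gradient estimates give
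\begin{equation}\label{eq:theta}
\theta=\xi+\eps G+O(t),\qquad\nabla\theta=\nabla\xi+\eps\nabla G+O(t/r)\,.
\end{equation}
Consequently
\begin{equation}\label{eq:V}
V:=|\nabla\theta|^2-1=O\Big(\frac\eps r+\frac{\eps^2}{r^2}\Big)\,.
\end{equation}
Throughout, $n$ is fixed and $t\to0$. The estimates are uniform on a square $|a|\le\delta$, $|B-B_0|\le\delta$ with $\delta$ small and fixed. We write
\[
u_B=e^{i\gamma\xi}\cos\frac{\pi\eta}{2B},\qquad\lambda_B=\gamma^2+\frac{\pi^2}{4B^2}-1\,.
\]

\begin{lemma}\label{lem:eigen}
For small $t$ there are $\lambda\in\R$ and a solution $u$ of $\Delta u+(|\nabla\theta|^2+\lambda)u=0$ with the above boundary conditions, both continuous in $(a,B)$, such that
\[
\lambda=\lambda_B+O(\eps),\qquad\|u-u_B\|_{H^1(\Omega)}=O(\eps)\,.
\]
At any fixed distance from the centers, $u-u_B=O(\eps)$ with all derivatives. Moreover, $u\circ\kappa=u$ in case {\rm(b)} and $u\circ\kappa=\bar u$ in case {\rm(c)}.
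\end{lemma}

\begin{proof}
Let $H_t$ be the real Hilbert space of all $v\in H^1(\Omega,\C)$ with $v=0$ on the sides of type Z and $\Im(e^{-i\varphi}v)=0$ on the sides of type L. Let $H_0$ be the corresponding space on $R$. The remaining boundary conditions are the natural ones for the form $\int|\nabla v|^2-|\nabla\theta|^2|v|^2$.

On $H_0$ the Dirichlet integral has the eigenbasis
\[
e^{i\gamma\xi}e^{ij\pi(\xi-A)/2A}\sin\frac{l\pi(\eta+B)}{2B},\qquad j\in\Z,\ l\ge1,
\]
with eigenvalues $(\gamma+\frac{j\pi}{2A})^2+(\frac{l\pi}{2B})^2$. For $B=B_0$ the eigenvalue $1$ requires $l=1$, because $2k>1$. It then requires $(4j-3)^2=9$ in case (a), and $(4nj-1)^2=1$ in the other cases. Hence $j=0$. For small $\delta$ the eigenvalue $1+\lambda_B$ is therefore simple and uniformly isolated.

Elements of $H_t$ vanish at both ends of each small semicircle around a center, so $\int|v|^2r^{-2}\le C\int|\nabla v|^2$. Let $\chi_t$ be a cut--off function at scale $t$ which is $0$ near $r\le t$ and $1$ for $r\ge2t$. Multiplication by $\chi_t$ then maps $H_t$ to $H_0$ with uniformly bounded norm, and changes $v$ in $L^2$ by $O(t)\|v\|_{H^1}$. Conversely, functions vanishing near the centers are dense in $H_0$. By Rellich's theorem, lower semicontinuity and the min--max principle, the eigenvalues of the Dirichlet integral on $H_t$ converge to those on $H_0$. By \eqref{eq:V} the potential $V$ changes the form only by $O(\eps)\int|\nabla v|^2$. Thus $-\Delta-|\nabla\theta|^2$ has exactly one eigenvalue $\lambda$ near $\lambda_B$, and it is simple and uniformly isolated.

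We have $|u_B|\le Cr$, and $(\Delta+1+\lambda_B)(\chi_tu_B)$ is $O(1/t)$ and supported in $r\le2t$. Hence $(\Delta+|\nabla\theta|^2+\lambda_B)(\chi_tu_B)$ is $O(\eps)$ in the dual of $H_t$. Let $u$ be the projection of $\chi_tu_B$ to the eigenspace of $\lambda$. The spectral theorem gives the two estimates, and $u$ inherits the continuity and the symmetry. The estimates for higher derivatives follow from elliptic regularity after reflection.
\end{proof}

Near a waist we need pointwise control. By symmetry it suffices to consider the upper one. We put
\[
U=\frac u{B-\eta},\qquad U_B=\frac{u_B}{B-\eta},\qquad c=U_B(p)=\frac{\pi}{2B}e^{i\gamma a}\,.
\]

\begin{lemma}\label{lem:pointwise}
There is a fixed $r_0>0$ such that for $t\le r\le r_0$
\[
U=U_B+e^{-i\pi/4}\,\bar c\,\frac{t^2}{r^2}+E,\qquad |E|+r|\nabla E|=O(\eps)\,.
\]
\end{lemma}

\begin{proof}
Regard $B-\eta$ as the radial variable of the second factor of $\R\times\R^3$. Since $u$ is odd across the upper side, $U$ is a smooth function on the shell $t\le r\le r_0$ in $\R^4$. It satisfies $\mathcal LU=0$ for the real operator $\mathcal L=\Delta_{\R^4}+1+\lambda+V$. As $r^{-2}$ is harmonic, \eqref{eq:V} and Lemma \ref{lem:eigen} give
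\[
|\mathcal LE|\le C\eps\Big(\frac1r+\frac\eps{r^2}\Big),\qquad E=O(\eps)\ \text{ on } r=r_0\,.
\]
On $r=t$ the boundary conditions read
\[
\Im(e^{i\pi/8}U)=0,\qquad(r\partial_r+1)\Re(e^{i\pi/8}U)=0\,.
\]
The function $c+e^{-i\pi/4}\bar c\,t^2/r^2$ satisfies them exactly, so $E$ satisfies them up to $O(t)$.

We use the barrier
\[
\Phi=2-r+\eps\log\frac1r+10\frac{t^2}{r^2}\,.
\]
Since $\eps|\log t|\le1$, we have $1\le\Phi\le13$, and $(r\partial_r+1)\Phi\le-1$ on $r=t$. Also $-\Delta_{\R^4}\Phi=3/r+2\eps/r^2$. For small $r_0$ and $\eps$ this gives $-\mathcal L\Phi\ge1/r+\eps/r^2$.

Let $E'$ be one of $\pm\Re(e^{i\pi/8}E)$, $\pm\Im(e^{i\pi/8}E)$, and suppose that $m=\max E'/\Phi$ is positive. Then $m\Phi-E'$ is non--negative and has a zero. At an interior zero we have $\mathcal L(m\Phi-E')\ge0$, and at a zero on $r=t$ we have $(r\partial_r+1)(m\Phi-E')\ge0$. Together with the bounds above, this gives $m\le C\eps$ wherever the zero lies. The gradient bound follows from elliptic estimates on rescaled dyadic shells.
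\end{proof}

We can now close the periods. Let $w_*$ be the value of $w$ at the midpoint of the upper waist.

\begin{prop}\label{prop:neck}
For small $t$ there are $a=O(\eps)$ and $B=B_0+O(\eps)$ such that $(\theta,u)$ is admissible, $dz\neq0$ on $\Omega$, and all periods vanish. In cases {\rm(b)} and {\rm(c)} we have $f\circ\kappa=\sigma_\kappa f$, where $\sigma_\kappa(z,w)=(z,-w)$ and $(\bar z,-\bar w)$ respectively. Moreover, with $f$ extended by reflection:
\begin{enumerate}
\item $f=f_0+O(\eps)$ uniformly on $\Omega$, and with all derivatives away from the centers.
\item In the variable $(\zeta-p)/t$, the maps $t^{-1}(f-(0,w_*))$ converge in $C^1_{\rm loc}(\C\setminus\{0\})$ to an embedding.
\item There is a fixed $r_1>0$ such that $|f(P)-f(P')|\ge\frac k2|P-P'|$ on the annulus $10t\le|\zeta-p|\le r_1$.
\end{enumerate}
\end{prop}

\begin{proof}
The eigenvalue $\lambda$ is positive for $B=B_0-\delta$ and negative for $B=B_0+\delta$. So its zero set in the square has a connected component which joins the sides $a=\pm\delta$. On this component $B=B_0+O(\eps)$, and $(\theta,u)$ is admissible.

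We fix the constant in $w$ by conditions which $w_0$ also satisfies. In case (a) we require that $\Re w(0)$ and the period of the right side vanish. In case (b) we require $w(0)=0$. In case (c) we require that both vertical sides have zero period, which is possible because the lines $e^{\pm i\pi/2n}\R$ are distinct. By \eqref{eq:theta} and the two lemmas,
\begin{equation}\label{eq:df}
|df-df_0|\le C\Big(\eps+\eps|\log r|+\frac{t^2}{r^2}\Big)\,.
\end{equation}
Integration gives (1). The period of the upper waist is therefore
\[
\Im w_*=b\sin\big((1-\gamma)a\big)+O(\eps)\,.
\]
It is continuous and changes sign on our component. We choose a zero, and then $a=O(\eps)$.

The other periods now vanish as well. In case (b), $\theta$ and $u$ are even in $\eta$, so $w$ is odd. In case (c), $w$ and $-\bar w\circ\kappa$ have the same differential and normalization, so they agree. In both cases $w$ is real on the lower waist and the vertical sides have zero period.

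In case (a) we have $(1-\gamma)A=\pi$, so on all three sides of type L the function $\Im w$ is constant and $\partial_\nu\Re w=0$. On the sides of type Z we have $\partial_\nu w=0=\partial_\nu\theta$. Integrating the real part of \eqref{eq:flux} gives $\int_{\partial\Omega}\Im w\,\partial_\nu\theta=0$. Only the left side contributes, and there $\partial_\nu\theta=-1+O(\eps)$. Hence its period vanishes.

Near $p$ we have $c=k+O(\eps)$ and $u\,d\theta=O(r+\eps)$, so Lemma \ref{lem:pointwise} yields
\begin{equation}\label{eq:dz}
dz=ke^{i\theta}\,d\Big[(B-\eta)\Big(1+e^{-i\pi/4}\frac{t^2}{r^2}\Big)\Big]+O(r+\eps)\,.
\end{equation}
Write $\zeta-p=re^{-i\alpha}$. The gradient of the bracket has the radial and angular components $(1-e^{-i\pi/4}t^2/r^2)\sin\alpha$ and $(1+e^{-i\pi/4}t^2/r^2)\cos\alpha$, so its length is at least $1/\sqrt2$. Together with (1), this shows that $dz\neq0$ on $\Omega$.

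Where $r=te^x$ with $x$ bounded, $\theta$ tends to $-\frac\pi8$. By \eqref{eq:dz} and \eqref{eq:dirac} the limit in (2) exists and equals
\begin{equation}\label{eq:lawlor}
\begin{aligned}
\hat z&=2ke^{-i\pi/4}\sin\alpha\,\big(\cos\tfrac\pi8\cosh x+i\sin\tfrac\pi8\sinh x\big),\\
\hat w&=2k\cos\alpha\,\big(\sin\tfrac\pi8\cosh x+i\cos\tfrac\pi8\sinh x\big).
\end{aligned}
\end{equation}
These formulas are compatible with the reflections, so they hold for all $(x,\alpha)$. They describe a Lawlor neck. It is embedded, because $(\hat z,\hat w)$ determines $e^{i\alpha}\cosh x$ and $e^{i\alpha}\sinh x$.

Finally, on the annulus in (3) the function $\theta$ is within $O(r_1+\eps)$ of $[-\frac\pi8,0]$. By \eqref{eq:dz} and \eqref{eq:dirac}, the differential of $k^{-1}(\Im w,-\Re z)$ differs from the identity by at most $1-\cos\frac\pi8+\frac1{100}+O(r_1+\eps)$. For small $r_1$ this is less than $\frac15$. Two points of an annulus are joined in it by a path of length at most $\frac\pi2$ times their distance. Since $1-\frac\pi{10}>\frac12$, claim (3) follows.
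\end{proof}

\begin{cor}\label{cor:minus2}
The closed non--orientable surface with $\chi=-2$ has a Hamiltonian stationary Lagrangian immersion into $\C^2$.
\end{cor}

\begin{proof}
In case (a) the isometries of the sides are $(-z,w)$ and $(\pm i\bar z,\bar w)$. They generate a group of order four, and the product of all three is the identity. Apply Proposition \ref{prop:closing} with $N=6$.
\end{proof}

\section{Embedded surfaces}

From now on $f$ is given by Proposition \ref{prop:neck} in case (b) or (c), so that $\gamma=-\frac13$ and $k^2=\frac89$. We first identify the closed surface. The isometries $(e^{\pm i\pi/2n}\bar z,e^{\pm i\pi/n}\bar w)$ of the vertical sides generate a dihedral group $\Gamma'$ of order $4n$, which contains $(-z,w)$. Together with the isometry $(-i\bar z,\bar w)$ of the upper waist they generate
\[
\Gamma=\big\{(c_1z,c_2w),\ (ic_1\bar z,c_2\bar w)\ \big|\ c_2^{2n}=1,\ c_1^2=c_2^{n+1}\big\}.
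\]
This group has order $8n$ and contains the isometry of the lower waist. The functions
\begin{equation}\label{eq:invariants}
\Re(z^2\bar w)\qquad\text{and}\qquad(|w|-w_*)\Im w^n
\end{equation}
are invariant under $\Gamma'$ and change sign under $\Gamma\setminus\Gamma'$. Taking $c_2=-1$ shows that $\sigma_\kappa\in\Gamma\setminus\Gamma'$ for either parity of $n$.

With $N=8$, Proposition \ref{prop:closing} gives an immersion $F$ of a surface with $\chi=-8n$. The involution $[g,P]\mapsto[g\sigma_\kappa,\kappa(P)]$ leaves $F$ invariant. Its fixed point set is open and closed because $F$ is locally injective, and is hence empty. We thus obtain a Hamiltonian stationary Lagrangian immersion of the quotient,
\[
F\colon M_n\to\C^2,\qquad\chi(M_n)=-4n\,.
\]

The same construction for $f_0$ on the whole rectangle gives a Klein bottle $K$. It is the cylinder $(\R/3\pi\Z)\times[-B_0,B_0]$ with $\xi$ and $\xi+\frac{3\pi}2$ identified on each boundary circle. We call the two resulting circles the \emph{cores}. By \eqref{eq:model}, $f_0$ maps each core bijectively onto the circle $z=0$, $|w|=b$, and has no other double points. The surface $M_n$ arises from $K$ by removing $2n$ discs along each core and identifying their boundaries in pairs.

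The first function in \eqref{eq:invariants} will separate the two sheets off the cores. On the cores we need the second one, and so we have to find the sign of $|w|-w_*$.

\begin{lemma}\label{lem:first order}
As $t\to0$, the function $(|w|-w_*)/\eps$ converges uniformly on the sides $\eta=B$ to a continuous odd function of $\xi$ which is positive for $0<\xi\le A$.
\end{lemma}

\begin{proof}
We argue along subsequences; the limit will not depend on the choice. By Lemma \ref{lem:eigen} we may assume that $\lambda_B/\eps\to\lambda_1$, and that $(u-u_B)/\eps$ converges, smoothly away from the centers, to some $u_1\in H_0$. Here and below $H_0$ and $G$ refer to $(a,B)=(0,B_0)$. Then
\begin{equation}\label{eq:linear}
\Delta u_1+u_1=-2G_\xi u_0+\lambda_1u_0\,.
\end{equation}
The right hand side is bounded, so by density this holds weakly against all of $H_0$. Testing with $u_0$ gives $\lambda_1=0$, since $G$ vanishes on the vertical sides. Thus $B-B_0=o(\eps)$.

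It follows that $(w-w_0)/\eps$ converges away from the centers to the normalized solution $w_1$ of the linearization of \eqref{eq:dirac}. By \eqref{eq:df} and $t/\eps\to0$, the convergence is uniform on $\Omega$, and $w_1$ is continuous. The limit in the lemma is therefore $\varrho(\xi)-\varrho(0)$, where
\[
\varrho(\xi)=\Re\big(e^{-4i\xi/3}w_1(\xi,B_0)\big)\,.
\]
Equation \eqref{eq:linear} determines $(u_1,w_1)$ up to real multiples of $(u_0,w_0)$, and so it determines $\varrho$ up to a constant.

We solve \eqref{eq:linear} by Fourier series. Let $C=\cosh$ for odd $n$ and $C=\sinh$ for even $n$. On the upper side $G_\eta$ is $-\pi$ times the Dirac mass at $\xi=0$. Hence
\[
G=\frac\pi A\sum_sG_s,\qquad G_s=-\cos s\xi\,\frac{C(s\eta)}{sC'(sB_0)},\qquad s=\frac{4nm}3,\quad m=1,3,5,\dots
\]
By orthogonality the series converges in the norm $\|G\|_{L^2}+\|u_0\nabla G\|_{L^2}$. This norm controls $(u_1,w_1)$ in $H^1$ modulo $\R(u_0,w_0)$, so we may work term by term.

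The harmonic conjugate of $G_s$ is $G_s^*=\sin s\xi\,C'(s\eta)/(sC'(sB_0))$. Reparametrizing $f_0$ by $\zeta\mapsto\zeta+\eps(G_s+iG_s^*)$ shows that
\[
(G_s\partial_\xi+G_s^*\partial_\eta)(u_0,w_0)
\]
solves the linearized equations for $G_s$. It contributes nothing to $\varrho$, but its first component equals $-\frac ks e^{-i\xi/3}\sin s\xi$ on the upper side. To correct this, put
\[
\mu_\pm=\sqrt{(s\mp\tfrac13)^2-1},\qquad d_\pm(\eta)=\frac{C(\mu_\pm\eta)}{C(\mu_\pm B_0)}\,,
\]
and add the following solution of \eqref{eq:helmholtz} and \eqref{eq:dirac} with $\theta=\xi$:
\begin{align*}
u_s&=\frac k{2is}\,e^{-i\xi/3}\big(e^{is\xi}d_+-e^{-is\xi}d_-\big),\\
w_s&=\frac{ik}{2s}\,e^{4i\xi/3}\Big((s+\tfrac23)e^{-is\xi}\frac{d_+'}{\mu_+^2}+(s-\tfrac23)e^{is\xi}\frac{d_-'}{\mu_-^2}\Big).
\end{align*}
For $n=m=1$ we have $\mu_+=0$, and $d_+'/\mu_+^2$ is to be read as $\eta$. By parity in $\eta$ and because $e^{2isA}=-1$, the sum satisfies all boundary conditions and the normalization of $w$. Up to a constant, and with convergence in $L^2$, we obtain
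\begin{equation}\label{eq:rho}
\varrho(\xi)=\frac{k\pi}{2A}\sum_sh(s)\frac{\sin s\xi}s,\qquad
h(s)=(s+\tfrac23)T(\mu_+)-(s-\tfrac23)T(\mu_-)\,.
\end{equation}
Here $T(\mu)$ is $\mu^{-1}\tanh\mu B_0$ for odd $n$ and $\mu^{-1}\coth\mu B_0$ for even $n$.

In both cases $T(\mu)=B_0^{-1}\sum_j(\mu^2+j^2k^2)^{-1}$, summed over all integers $j\equiv n\bmod 2$. With $D_j=s^2+(j^2-1)k^2$ we have $\mu_\pm^2+j^2k^2=D_j\mp\frac23s>0$ for $s\ge\frac{4n}3$, and thus
\[
h(s)=\frac4{3B_0}\sum_j\frac{D_j+s^2}{D_j^2-\frac49s^2}\,.
\]
Each term is positive. Its derivative with respect to $s^2$ has the sign of $-\frac49s^2+D_j(\frac49-2s^2)$, which is negative. So $h$ is positive and strictly decreasing.

Put $\phi=\frac{4n}3\xi\in(0,\frac\pi2]$. The partial sums
\[
\sum_{m=1,3,\dots,2l-1}\frac{\sin m\phi}m=\int_0^\phi\frac{\sin2ly}{2\sin y}\,dy
\]
are positive, because $1/\sin y$ decreases on $(0,\frac\pi2]$. By summation by parts, all partial sums in \eqref{eq:rho} are bounded below by one fixed positive multiple of $(h(\frac{4n}3)-h(4n))\sin\phi$. The series is odd and $\varrho$ is continuous, so the series represents $\varrho(\xi)-\varrho(0)$. This proves the lemma.
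\end{proof}

\begin{lemma}\label{lem:sign}
For small $t$ we have $(|w|-w_*)\Im w^n>0$ at all points of $\Omega$ with $\eta=B$ and $r\ge10t$.
\end{lemma}

\begin{proof}
We show that both factors have the sign of $\xi-a$. For $\eta=B$, equation \eqref{eq:dirac} gives $w_\xi=ie^{i\theta}\bar U$. Put $\psi=\eps\log\frac1r$, so that $0<\psi\le\frac\pi8+O(\eps)$ for $t\le r\le r_0$. In this range \eqref{eq:theta}, Lemma \ref{lem:pointwise} and Proposition \ref{prop:neck}(1) yield
\begin{equation}\label{eq:logw}
\partial_\xi\log w=\frac{4i}3\,e^{-i\psi}\Big(1+e^{i\pi/4}\frac{t^2}{r^2}\Big)+O(\eps)\,.
\end{equation}
For $r\ge r_0$ we have $\partial_\xi\log w=\frac{4i}3+O(\eps)$. Hence $\arg w$ increases strictly with $\xi$. It equals $0$ at both ends of the waist and $\pm\frac\pi{2n}$ at $\xi=\pm A$. This gives the sign of $\Im w^n$.

The real part of \eqref{eq:logw} is at least $\frac43(\sin\psi-t^2/r^2)-C\eps$. For $10t\le r\le\sqrt t$ we have $\psi\ge\frac\pi{17}$, and for $\sqrt t\le r\le r_0$ we have $t^2/r^2\le t=o(\eps)$. So $t^2/r^2\le\psi/4$ in both ranges. Fix $r_2\le r_0$ so small that $C\eps\le\psi/4$ for $r\le r_2$. Then $|w|$ increases with $\xi$ where $10t\le r\le r_2$.

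At $r=10t$, the formula for $\hat w$ in \eqref{eq:lawlor} shows that $|w|-w_*$ has the sign of $\xi-a$. By monotonicity the same is true for $10t\le r\le r_2$. For $r\ge r_2$ it follows from Lemma \ref{lem:first order}.
\end{proof}

\begin{theorem}\label{thm:embedded}
For every $n\ge1$ and all sufficiently small $t$, the Hamiltonian stationary Lagrangian immersion $F\colon M_n\to\C^2$ is an embedding.
\end{theorem}

\begin{proof}
Suppose that $F$ has double points for a sequence $t\to0$. Using $\Gamma$ and $\kappa$, we write them as distinct points $[1,P]$ and $[g,P']$, with $P$ and $P'$ in the upper half of $\Omega$. Thus
\[
f(P)=gf(P')\,.
\]
After passing to a subsequence, $g$ is fixed, $P\to P_0$ and $P'\to P_0'$. Then $f_0(P_0)=gf_0(P_0')$.

Away from the centers of the discs, $F$ converges smoothly to the immersion $f_0$ of $K$. So if the two limit points coincide in $K$, they are a center. If they do not, they lie on different cores. In either case $P_0$ and $P_0'$ lie on the upper side of the rectangle.

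Assume first that $r(P)/t$ is bounded along a subsequence; the case of $P'$ is the same. Then $f_0(P_0')=g^{-1}(0,b)$, so the argument of $w_0(P_0')$ is a multiple of $\frac\pi n$. It also lies in $[-\frac\pi{2n},\frac\pi{2n}]$, and is therefore zero. Hence $P_0'=iB_0$ and $g$ fixes $(0,b)$, which means that $g$ belongs to the group generated by $(-z,w)$ and $(-i\bar z,\bar w)$. In particular $f(P')-(0,w_*)=O(t)$, and Proposition \ref{prop:neck}(3) gives $r(P')=O(t)$. Both points thus lie in a fixed compact part of the same rescaled neck. This contradicts Proposition \ref{prop:neck}(2).

We may now assume that $r(P)/t$ and $r(P')/t$ tend to infinity. If $g\in\Gamma'$, the two limit points lie on the same core. They are then the same center, and $g$ is the identity or $(-z,w)$. So both points lie in the annulus of Proposition \ref{prop:neck}(3), on which $f$ is injective.

Finally, let $g\notin\Gamma'$. At $P$ and $P'$ we have
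\[
z=(B-\eta)e^{i\theta}\big(ke^{-i\xi/3}+o(1)\big),\qquad w=be^{4i\xi/3}+o(1)\,.
\]
Unless $\eta=B$, the number $z^2\bar w$ is therefore non--zero and has argument $2(\theta-\xi)+o(1)$. By \eqref{eq:theta} this is within $o(1)$ of $[-\frac\pi4,0]$, so $\Re(z^2\bar w)>0$. Since $g$ reverses the sign of this function, both $P$ and $P'$ must satisfy $\eta=B$. By Lemma \ref{lem:sign}, the second function in \eqref{eq:invariants} is then positive at $f(P)$ and at $f(P')$. But $g$ reverses its sign too, which is a contradiction.
\end{proof}

Combining our constructions with the restrictions recalled in the introduction, we obtain the classification.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected surface.
\begin{enumerate}
\item $M$ has a Hamiltonian stationary Lagrangian immersion into $\C^2$ if and only if $\chi(M)$ is even and $M$ is not the sphere.
\item $M$ has a Hamiltonian stationary Lagrangian embedding into $\C^2$ if and only if it has a Lagrangian embedding, that is, if and only if $M$ is the torus or is non--orientable with $\chi(M)=-4n$ for some $n\ge1$.
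\end{enumerate}
\end{theorem}

\begin{proof}
Only existence remains to be shown. A product of circles is an embedded torus, $f_0$ immerses the Klein bottle, and Theorem \ref{thm:genus} gives the orientable surfaces of genus at least two.

The surface of Corollary \ref{cor:minus2} has fundamental group $\langle a_1,\dots,a_4\mid a_1^2a_2^2a_3^2a_4^2\rangle$ with orientation reversing generators. Mapping them to $0,1,-1,0\in\Z/m\Z$ defines a connected covering of degree $m$. It is non--orientable because $a_1$ lifts to a loop, and it has $\chi=-2m$. This proves (1).

The embedded Lagrangian surface $M_n$ of Theorem \ref{thm:embedded} has $\chi=-4n$. It is not a torus and is hence non--orientable. This proves (2).
\end{proof}

\end{document}
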